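\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\hT}{\widehat{\mathcal T}}
\newcommand{\rp}{\mathrm p}
\newcommand{\rd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
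\newcommand{\nr}[1]{\lVert #1\rVert}
\newcommand{\en}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\Cmon}{C_{\mathrm{mon}}}
\newcommand{\Cmark}{C_{\mathrm{mark}}}
\newcommand{\Clin}{C_{\mathrm{lin}}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\REF}{REFINE}

\begin{document}

\title[Instance optimal GOAFEM for nonsymmetric problems]
{Instance Optimality of Goal-Oriented Adaptive Finite Element Methods for Nonsymmetric Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a goal-oriented adaptive finite element method (GOAFEM) with D\"orfler marking is instance optimal for second order nonsymmetric linear elliptic equations. Each computed mesh has primal and dual error estimators no larger than those of any admissible mesh with a fixed fraction as many elements. This holds in every dimension $d\ge2$, for every polynomial degree and for every marking parameter $\theta\in(0,1)$, without coarsening and without interior nodes. For coercive problems the initial mesh need not be fine. The method chooses between the primal and dual D\"orfler sets so as to balance the total numbers of marks spent on the two problems. The proof also shows that the standard adaptive method with D\"orfler marking is instance optimal. Finally, we show by an example that marking the union of the two sets, as proposed by Holst and Pollock, can miss the optimal rate in the goal functional for every $\theta$.
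\end{abstract}

\maketitle

{\scriptsize\tableofcontents}

\section{Introduction}\label{sec:intro}

This article concerns the complexity of goal-oriented adaptive finite element methods (GOAFEM) for the Dirichlet problem
\begin{equation}\label{strong}
-\nabla\cdot(A\nabla u)+b\cdot\nabla u+cu=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
on a bounded polyhedral Lipschitz domain $\Omega\subset\R^d$, $d\ge2$. The quantity to be computed is $g(u)=\int_\Omega gu\,dx$. With
\[
a(u,v)=\int_\Omega A\nabla u\cdot\nabla v+(b\cdot\nabla u)v+cuv\,dx,\qquad a^*(z,v)=a(v,z),\qquad f(v)=\int_\Omega fv\,dx,
\]
the primal and dual solutions $u,z\in H^1_0(\Omega)$ are defined by
\begin{equation}\label{weak}
a(u,v)=f(v),\qquad a^*(z,v)=g(v)\qquad\text{for all }v\in H^1_0(\Omega).
\end{equation}
On the $k$th adaptive mesh $\cT_k$, the goal error $|g(u)-g(u_k)|$ is bounded by a multiple of $\eta_k\zeta_k$, the product of the primal and dual residual estimators. The task is to make this product small with few elements.

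Holst and Pollock~\cite{HP} mark the union of a primal and a dual D\"orfler set. For Lipschitz $A$, divergence-free $b$, $c\ge0$ and a sufficiently fine initial mesh, they prove that both quasi-errors contract, so that the goal error decays geometrically in $k$. Their complexity bound does not give optimality with respect to the goal, although their experiments suggest it.

Optimal algebraic rates are known for other markings. Mommer and Stevenson~\cite{MS} had treated symmetric problems by marking the smaller of the two sets. If $u$ and $z$ can be approximated at rates $s$ and $t$, their method attains the rate $s+t$; see also the weighted marking of~\cite{BET}. Building on~\cite{FFP,CFPP}, Feischl, Praetorius and van der Zee~\cite{FPZ} obtained the rate $s+t$ for coercive nonsymmetric problems without a fine initial mesh. This was extended to inexact solvers and total cost in~\cite{BBPS}, and to several goals, for symmetric problems, in~\cite{BBHIP}. All of these rate results require a sufficiently small D\"orfler parameter $\theta$. Diening and Storn~\cite{DS} recently removed this restriction for the standard adaptive method (AFEM) applied to the Poisson problem.

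\emph{Instance optimality} is stronger than rate optimality. It asks that each computed mesh compete with every admissible mesh of proportionally smaller size, whatever the decay of the best approximation error. For methods without coarsening it was established by Diening, Kreuzer and Stevenson~\cite{DKS}, and in the goal-oriented setting by Innerberger and Praetorius~\cite{IP}. Both papers treat symmetric problems in two dimensions and use a modified maximum marking. To our knowledge, instance optimality without coarsening has not been proved for $d\ge3$, for nonsymmetric problems, or for D\"orfler marking; see the recent discussion in~\cite{Li}.

We prove it in all three cases. Let $N_k=\#\cT_k-\#\cT_0$, and let $\sigma_N(u)$ and $\sigma_N(z)$ be the smallest values of the primal and of the dual estimator over all admissible meshes with at most $\#\cT_0+N$ elements. Our main result, Theorem~\ref{thm:main}, is that for every $\theta\in(0,1)$ a GOAFEM with D\"orfler marking satisfies
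\begin{equation}\label{intro_main}
\eta_k\le C\sigma_{N_k/C}(u),\qquad \zeta_k\le C\sigma_{N_k/C}(z),\qquad |g(u)-g(u_k)|\le C\sigma_{N_k/C}(u)\,\sigma_{N_k/C}(z),
\end{equation}
with $C$ independent of $k$, $f$ and $g$. The marking differs from that of~\cite{MS} in one respect: it compares the accumulated numbers of primal and dual marks, instead of the current ones. The first inequality in~\eqref{intro_main} also holds for the unmodified standard AFEM. The range of $\theta$ cannot be enlarged, since $\theta=1$ in general gives uniform refinement.

For the union marking of~\cite{HP} we prove that at each step at least one of the first two inequalities in~\eqref{intro_main} holds. The third is false. Theorem~\ref{thm:counter} gives data for which the union marking reduces the goal error only algebraically in $\#\cT_k$, while our method reduces it exponentially.

The proof of~\eqref{intro_main} rests on three preliminary results.
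\begin{enumerate}
\item[1)] Linear convergence (\S\ref{sec:linear}): $m$ D\"orfler steps reduce the estimator by a factor $C\alpha^m$, $\alpha<1$. This is known~\cite{FFP,FPZ,Fe}. We include a short proof because we need constants that are uniform over all data and all nested sequences of meshes.
\item[2)] Common coarsening (\S\ref{sec:meet}): the finest common coarsening of two meshes satisfies
\[
\eta_{\cT\wedge\cT'}\le C(\eta_\cT+\eta_{\cT'}).
\]
This is a relative of the lower diamond estimate of~\cite{DKS}. We deduce it from a theorem of Veeser~\cite{Ve}.
\item[3)] Estimator concentration (\S\ref{sec:conc}): if $\cT'$ refines $\cT$, there is $\cN\subset\cT$ with
\[
\#\cN\le C_\eps\,\#(\cT\setminus\cT'),\qquad \eta_\cT(\cT\setminus\cN)\le\eta_{\cT'}+\eps\,\eta_\cT .
\]
This type of estimate, and its use to reach all $\theta<1$, are due to Diening and Storn~\cite{DS}. They prove a version with $\#\cT'-\#\cT$ in place of $\#(\cT\setminus\cT')$ for the Poisson problem, using fractional Sobolev stability of the Ritz projection. We need the smaller count and the general operator, and we give a different proof.
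\end{enumerate}
The step from rates to instance optimality is in \S\ref{sec:count}. Stevenson's comparison argument~\cite{St07} bounds each marked set by the size of a competing mesh $\cT_*$. We bound it instead by the number of current elements that are bisected \emph{both} in $\cT_*$ \emph{and} by the algorithm within a fixed number of further D\"orfler steps. Each bisection of $\cT_*$ is then charged a bounded number of times over the whole run.

\medskip
\noindent\textbf{\emph{Outline of the paper.}}
The setting and the marking rules are fixed in \S\ref{sec:setup}. Linear convergence is proved in \S\ref{sec:contraction} and instance optimality in \S\ref{sec:complexity}. The example for the union marking is given in \S\ref{sec:example}, and \S\ref{sec:end} lists what remains open.

\section{Problem class, discretization, goal-oriented AFEM}\label{sec:setup}

\subsection{Problem class and norms}

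Let $\cT_0$ be a conforming simplicial mesh of $\Omega$, and let $\langle\cdot,\cdot\rangle$ denote the $L_2$ inner product.

\begin{assumption}[Problem data]\label{as:data}\leavevmode
\begin{enumerate}
\item[1)] $A$ is symmetric, uniformly positive definite, and Lipschitz on each element of $\cT_0$.
\item[2)] $b\in L_\infty(\Omega)^d$, $\Div b\in L_\infty(\Omega)$ and $c\in L_\infty(\Omega)$.
\item[3)] $f,g\in L_2(\Omega)$.
\end{enumerate}
\end{assumption}

In particular $A$ may jump across faces of $\cT_0$. We use the norm $\en v=\langle A\nabla v,\nabla v\rangle^{1/2}$, which is equivalent to the $H^1$ norm on $H^1_0(\Omega)$. Integration by parts shows that $a^*$ is the form with coefficients $(A,-b,c-\Div b)$. Every statement proved below for the primal problem therefore holds for the dual problem too.

\subsection{Finite element approximation}\label{sec:mesh}

Let $\T$ be the set of conforming meshes obtained from $\cT_0$ by newest vertex bisection, in the $d$-dimensional form of~\cite{St08}. For real $N\ge0$ let $\T_N=\{\cT\in\T:\#\cT-\#\cT_0\le N\}$. Fix $n\ge1$, and let $\V_\cT\subset H^1_0(\Omega)$ be the space of continuous piecewise polynomials of degree at most $n$ on $\cT$.

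\begin{assumption}[Mesh and stability]\label{as:mesh}\leavevmode
\begin{enumerate}
\item[1)] The labeling of $\cT_0$ satisfies the usual matching condition of~\cite{BDD,St08}.
\item[2)] There is $\beta>0$ such that, for $\V=H^1_0(\Omega)$ and for each $\V=\V_\cT$ with $\cT\in\T$,
\begin{equation}\label{infsup}
\beta\en v\le\sup\{a(v,\psi):\psi\in\V,\ \en\psi\le1\}\qquad\text{for all }v\in\V,
\end{equation}
and likewise for $a^*$.
\end{enumerate}
\end{assumption}

If $c-\frac12\Div b\ge0$, as in~\cite{HP}, then $a(v,v)\ge\en v^2$, and~\eqref{infsup} holds with $\beta=1$ however coarse $\cT_0$ is. It likewise holds for every coercive form. For an indefinite but well-posed problem it holds once $\cT_0$ is fine enough~\cite{SW}.

Both assumptions are in force throughout. We write $X\lesssim Y$ for $X\le CY$. In \S\S\ref{sec:setup}--\ref{sec:complexity}, constants depend only on $\Omega$, $\cT_0$, $n$, $A$, $b$, $c$, $\beta$, the marking parameters, and any parameters named in the statement. They do not depend on $f$ or $g$.

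The Galerkin projection $G_\cT w\in\V_\cT$ of $w\in H^1_0(\Omega)$ is defined by $a(w-G_\cT w,\psi)=0$ for all $\psi\in\V_\cT$. By~\eqref{infsup},
\begin{equation}\label{cea}
\en{w-G_\cT w}\lesssim\min_{v\in\V_\cT}\en{w-v}.
\end{equation}
We put $u_\cT=G_\cT u$, and define $z_\cT$ in the same way from $a^*$ and $z$.

For an element $T$, let $h_T=|T|^{1/d}$, let $\gen T$ be its generation, and let $\omega_T$ be the union of $T$ and its face neighbors. Let $\cB(\cT)$ be the set of simplices that were bisected in producing $\cT$ from $\cT_0$. Then $\#\cB(\cT)=\#\cT-\#\cT_0$, and $\cT'$ refines $\cT$, written $\cT\le\cT'$, exactly when $\cB(\cT)\subset\cB(\cT')$. We use the following known facts.
\begin{enumerate}
\item[(R1)] The meshes in $\T$ are uniformly shape regular, and $h_T$, $\diam T$ and $2^{-(\gen T)/d}$ are comparable~\cite{St08}.
\item[(R2)] Any $\cT,\cT'\in\T$ have an overlay $\cT\vee\cT'\in\T$ with $\cB(\cT\vee\cT')=\cB(\cT)\cup\cB(\cT')$~\cite{St07,CKNS}.
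\item[(R3)] For $\cM\subset\cT$ there is a coarsest mesh $\cT'=\REF(\cT,\cM)$ in $\T$ with $\cT'\ge\cT$ and $\cM\subset\cB(\cT')$. For each $T'\in\cT'\setminus\cT$ there is $T\in\cM$ with
\[
\gen T'\le\gen T+1,\qquad\dist(T,T')\lesssim h_{T'}.
\]
This is~\cite[Theorems 5.1 and 5.2]{St08} for one marked element, and follows by (R2) for several.
\item[(R4)] If $\cT_{j+1}=\REF(\cT_j,\cM_j)$ for $0\le j<k$, then $\#\cT_k-\#\cT_0\lesssim\sum_{j<k}\#\cM_j$; see~\cite{BDD} and~\cite[Theorem 6.1]{St08}.
\end{enumerate}

We record two consequences. First, let $\cF$ be a finite set of bisection simplices that contains all ancestors of its members. Start from $\cT_0$, and repeatedly mark and refine the current elements that lie in $\cF$. By (R3) this ends with the coarsest mesh $\cT[\cF]\in\T$ such that $\cF\subset\cB(\cT[\cF])$. Each member of $\cF$ is marked at most once, so (R4) gives
\begin{equation}\label{closure}
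\#\cT[\cF]-\#\cT_0\lesssim\#\cF .
\end{equation}
Second, define $\cT\wedge\cT'=\cT[\cB(\cT)\cap\cB(\cT')]$. By minimality both $\cT$ and $\cT'$ refine this mesh. Hence
\begin{equation}\label{meet}
\cB(\cT\wedge\cT')=\cB(\cT)\cap\cB(\cT'),\qquad\text{and therefore}\qquad\cT\wedge\cT'\subset\cT\cup\cT'.
\end{equation}

\subsection{Goal-oriented AFEM (GOAFEM)}\label{sec:alg}

The method iterates
\[
\text{SOLVE}\to\text{ESTIMATE}\to\text{MARK}\to\text{REFINE},
\]
starting from $\cT_0$. A subscript $k$ stands for $\cT_k$.

\medskip
\noindent\textbf{\emph{Procedure SOLVE.}}
Compute $u_k$ and $z_k$. Inexact solves are discussed in Remark~\ref{rem:inexact}.

\medskip
\noindent\textbf{\emph{Procedure ESTIMATE.}}
For $v\in\V_\cT$ define elementwise
\[
\cL v=\nabla\cdot(A\nabla v)-b\cdot\nabla v-cv,\qquad
\cL^*v=\nabla\cdot(A\nabla v)+b\cdot\nabla v-(c-\Div b)v.
\]
On an interior face let $J(v)$ be the sum of the two outward normal components of $A\nabla v$, and put $J(v)=0$ on $\partial\Omega$. The indicators are
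\begin{align*}
\eta_\cT^2(v,T)&=h_T^2\nr{f+\cL v}_{L_2(T)}^2+h_T\nr{J(v)}_{L_2(\partial T)}^2,\\
\zeta_\cT^2(v,T)&=h_T^2\nr{g+\cL^*v}_{L_2(T)}^2+h_T\nr{J(v)}_{L_2(\partial T)}^2 .
\end{align*}
The same expressions with $f=0$ and $g=0$ define seminorms $\mu_\cT(v,T)$ and $\mu^*_\cT(v,T)$. For $\cS\subset\cT$ let $\eta_\cT^2(v,\cS)=\sum_{T\in\cS}\eta^2_\cT(v,T)$, and similarly for $\zeta$, $\mu$, $\mu^*$. We abbreviate
\[
\eta_\cT(\cS)=\eta_\cT(u_\cT,\cS),\quad\eta_\cT=\eta_\cT(\cT),\qquad
\zeta_\cT(\cS)=\zeta_\cT(z_\cT,\cS),\quad\zeta_\cT=\zeta_\cT(\cT),
\]
and set
\[
\sigma_N(u)=\min_{\cT\in\T_N}\eta_\cT,\qquad\sigma_N(z)=\min_{\cT\in\T_N}\zeta_\cT .
\]
The standard a posteriori bounds~\cite{MN,CKNS} show that $\eta_\cT$ is equivalent to the total error, that is, $\en{u-u_\cT}$ plus oscillation. Thus Theorem~\ref{thm:main} can equally be read in terms of total errors.

\medskip
\noindent\textbf{\emph{Procedure MARK.}}
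Fix $0<\theta\le\bar\theta<1$ and $\Cmark\ge1$. Let $m^\rp_\cT$ be the least cardinality of a set $\cS\subset\cT$ with $\eta_\cT(\cS)\ge\bar\theta\eta_\cT$, and define $m^\rd_\cT$ likewise from $\zeta$. Choose D\"orfler sets~\cite{Do} $\cM_k^\rp,\cM_k^\rd\subset\cT_k$ with
\begin{equation}\label{dorfler}
\begin{aligned}
\eta_k(\cM_k^\rp)&\ge\theta\eta_k,&\qquad\#\cM_k^\rp&\le\Cmark\,m_k^\rp,\\
\zeta_k(\cM_k^\rd)&\ge\theta\zeta_k,&\#\cM_k^\rd&\le\Cmark\,m_k^\rd .
\end{aligned}
\end{equation}
The usual marking with nearly minimal cardinality is the case $\bar\theta=\theta$. Our method uses the following rule.
\begin{enumerate}
\item[(B)] \emph{Balanced marking.} Keep two counters, with $W_0^\rp=W_0^\rd=0$. Select $\cM_k^\rp$ if
\[
W_k^\rp+\#\cM_k^\rp\le W_k^\rd+\#\cM_k^\rd,
\]
and select $\cM_k^\rd$ otherwise. Add the cardinality of the selected set to its counter, and leave the other counter unchanged. Let $\cM_k$ be the selected set, or any subset of $\cT_k$ that contains it and has at most $\Cmark$ times as many elements.
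\end{enumerate}
We analyze two existing rules along with it.
\begin{enumerate}
\item[(S)] \emph{Standard AFEM:} $\cM_k=\cM_k^\rp$.
\item[(U)] \emph{Union marking}~\cite{HP}: $\cM_k=\cM_k^\rp\cup\cM_k^\rd$.
\end{enumerate}
If the two D\"orfler sets have comparable cardinalities throughout a run, then (U) is a special case of (B) for a suitable $\Cmark$.

\medskip
\noindent\textbf{\emph{Procedure REFINE.}}
Set $\cT_{k+1}=\REF(\cT_k,\cM_k)$. Only one bisection of each marked element is required.

\section{Contraction and convergence}\label{sec:contraction}

\subsection{Residual estimates}

We recall some standard estimates; see~\cite{CKNS,HP}. Let $\cT\le\cT'$, $v,\tilde v\in\V_\cT$, $T\in\cT$ and $\cS\subset\cT$. Inverse and trace inequalities give the local perturbation bounds
\begin{equation}\label{pert}
\mu_\cT(v,T)\lesssim\nr v_{H^1(\omega_T)},\qquad
|\eta_\cT(v,\cS)-\eta_\cT(\tilde v,\cS)|\le\mu_\cT(v-\tilde v,\cS)\lesssim\en{v-\tilde v}.
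\end{equation}
Since $J(v)$ vanishes on new faces inside $T$, we have the reduction property
\begin{equation}\label{red}
\begin{aligned}
\eta_{\cT'}(v,T)&=\eta_\cT(v,T)&&\text{if }T\in\cT',\\
\sum_{T'\in\cT',\,T'\subset T}\eta_{\cT'}^2(v,T')&\le2^{-1/d}\eta_\cT^2(v,T)&&\text{if }T\notin\cT'.
\end{aligned}
\end{equation}
For $w\in H^1_0(\Omega)$ put $[w]_T=h_T^{-1}\nr w_{L_2(T)}+\nr{\nabla w}_{L_2(T)}$. Elementwise integration by parts gives
\begin{equation}\label{ibp}
f(w)-a(v,w)=\sum_{T\in\cT}\Big(\langle f+\cL v,w\rangle_T-\tfrac12\langle J(v),w\rangle_{\partial T}\Big),
\end{equation}
and by the trace inequality the term for $T$ is $\lesssim\eta_\cT(v,T)[w]_T$ in absolute value. Taking $f=0$ gives the corresponding statements for $\mu$.

The Scott--Zhang interpolant~\cite{SZ} $I\colon H^1_0(\Omega)\to\V_\cT$ can be chosen, for given $\cT\le\cT'$, so that
\begin{equation}\label{sz}
\sum_{T\in\cT}[\psi-I\psi]_T^2\lesssim\en\psi^2,\qquad
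\psi-I\psi=0\ \text{ on each }T\in\cT\cap\cT'\ \text{ if }\psi\in\V_{\cT'}.
\end{equation}
For the second property, at each interior node that lies in an element of $\cT\cap\cT'$ one averages over a face of such an element.

Taking $v=u_\cT$ and $w=\psi-I\psi$ in~\eqref{ibp} and using~\eqref{infsup} gives the first estimate below. The second follows from~\eqref{cea}, and the third from~\eqref{pert} and~\eqref{red}:
\begin{equation}\label{rel}
\en{u-u_\cT}\lesssim\eta_\cT,\qquad\en{u_{\cT'}-u_\cT}\lesssim\eta_\cT,\qquad\eta_{\cT'}\le\Cmon\,\eta_\cT .
\end{equation}
Here $\Cmon\ge1$. Galerkin orthogonality then bounds the goal error:
\begin{equation}\label{goal}
|g(u)-g(u_\cT)|=|a(u-u_\cT,z-z_\cT)|\lesssim\eta_\cT\zeta_\cT .
\end{equation}

\subsection{Quasi-orthogonality}

The next lemma is a consequence of the relaxed quasi-orthogonality of Feischl~\cite{Fe}. For~\eqref{strong} there is a direct proof, which uses compactness of the lower order terms as in~\cite{FFP}.

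\begin{lemma}[Quasi-orthogonality]\label{lem:qo}
For each $\eps>0$ there is $C_\eps$ with the following property. If $w\in H^1_0(\Omega)$, $\hT_0\le\dots\le\hT_m$ in $\T$, and $w_i=G_{\hT_i}w$, then
\[
\sum_{i<m}\en{w_{i+1}-w_i}^2\le(C_\eps+\eps m)\,\en{w-w_0}^2 .
\]
\end{lemma}

\begin{proof}
Let $(\cdot,\cdot)$ be the inner product of $\en\cdot$, and write $a(v,\psi)=(v+Bv,\psi)$. Since $\en{B^*\psi}\lesssim\nr\psi_{L_2}$, the operator $B$ is compact. Let $Q_i$ be the orthogonal projection onto the orthogonal complement of $\V_{\hT_i}$ in $\V_{\hT_{i+1}}$, and let $e_i=w-w_i$. Then $Q_ie_i=Q_ie_0$, and for $\psi\in\V_{\hT_{i+1}}$
\[
a(w_{i+1}-w_i,\psi)=a(e_i,\psi)=a(e_i,Q_i\psi)=(Q_ie_0+Q_iBe_i,\psi).
\]
By~\eqref{infsup} and~\eqref{cea},
\[
\en{w_{i+1}-w_i}\lesssim\en{Q_ie_0}+\nr{Q_iB}\,\en{e_0}.
\]
Split $B=B_1+B_2$, where $B_1$ has finite rank and $\nr{B_2}$ is as small as we please. The ranges of the $Q_i$ are mutually orthogonal. Hence $\sum_i\en{Q_ie_0}^2\le\en{e_0}^2$ and, with the Hilbert--Schmidt norm,
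\[
\sum_{i<m}\nr{Q_iB}^2\le2\nr{B_1}_{\mathrm{HS}}^2+2m\nr{B_2}^2.\qedhere
\]
\end{proof}

\subsection{Linear convergence}\label{sec:linear}

We state the contraction argument abstractly, since it is used a second time in \S\ref{sec:decay}.

\begin{lemma}[Contraction]\label{lem:contr}
Let $w_i=G_{\hT_i}w$ for a finite or infinite sequence $\hT_0\le\hT_1\le\cdots$ in $\T$. Suppose that numbers $\nu_i\ge0$ satisfy
\[
\en{w-w_i}\le C_1\nu_i,\qquad\nu_{i+1}\le\rho\nu_i+C_1\en{w_{i+1}-w_i},
\]
with $0<\rho<1$. Then $\nu_{i+m}\le C\alpha^m\nu_i$, where $C$ and $\alpha\in(0,1)$ depend on $C_1$ and $\rho$ but not on $w$ or the meshes.
\end{lemma}

\begin{proof}
For $j\ge i$, \eqref{cea} gives $\en{w_{j+1}-w_j}\lesssim\en{w-w_i}\lesssim\nu_i$. Iterating the recursion, we get $\nu_j\lesssim\nu_i$ for all $j\ge i$. Let $X^2=\sum_{j=i+1}^{i+m}\nu_j^2$. The triangle inequality in $\ell_2$ and Lemma~\ref{lem:qo} give
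\[
X\le\rho(\nu_i+X)+C_1^2(C_\eps+\eps m)^{1/2}\nu_i .
\]
Hence $m\nu_{i+m}^2\lesssim X^2\lesssim(1+C_\eps+\eps m)\nu_i^2$, with implied constants independent of $\eps$ and $m$. Choosing first $\eps$ small and then $m=m_0$ large gives $\nu_{i+m_0}\le\nu_i/2$ for all $i$. Together with $\nu_j\lesssim\nu_i$ this proves the claim.
\end{proof}

Given nested meshes $\cT_0\le\cT_1\le\cdots$, call $k$ a \emph{primal step} if $\eta_k(\cT_k\setminus\cT_{k+1})\ge\theta\eta_k$. Define \emph{dual steps} in the same way with $\zeta$.

\begin{theorem}[Linear convergence]\label{thm:lin}
There are $\Clin$ and $\alpha\in(0,1)$ such that, for any nested meshes and $k\le k'$,
\begin{equation}\label{lin}
\eta_{k'}\le\Clin\,\alpha^m\eta_k
\end{equation}
whenever $\{k,\dots,k'-1\}$ contains $m$ primal steps. The same holds for $\zeta$ and dual steps. If every step is primal or dual, then
\begin{equation}\label{linprod}
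\eta_{k'}\zeta_{k'}\le\Clin^2\,\alpha^{k'-k}\eta_k\zeta_k .
\end{equation}
\end{theorem}

\begin{proof}
Let $\hT_0,\dots,\hT_{m-1}$ be the meshes at these primal steps, and let $\hT_m=\cT_{k'}$. By~\eqref{pert}, \eqref{red} and~\eqref{rel}, Lemma~\ref{lem:contr} applies with $w=u$, $\nu_i=\eta_{\hT_i}$ and $\rho^2=1-(1-2^{-1/d})\theta^2$. Since $\nu_0\le\Cmon\eta_k$, we obtain~\eqref{lin}. Multiplying the primal and dual estimates gives~\eqref{linprod}.
\end{proof}

\section{Complexity}\label{sec:complexity}

\subsection{The estimator on a common coarsening}\label{sec:meet}

Veeser~\cite{Ve} proved that, for shape regular conforming meshes $\cT$ of a Lipschitz domain and all $w\in H^1_0(\Omega)$,
\begin{equation}\label{veeser}
\min_{v\in\V_\cT}\nr{\nabla(w-v)}_{L_2(\Omega)}^2\le C\sum_{T\in\cT}\min_{p\in\PP_n}\nr{\nabla(w-p)}_{L_2(T)}^2 .
\end{equation}
Here $\PP_n$ is the space of polynomials of degree at most $n$, and $C$ depends only on $d$, $n$ and the shape regularity.

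\begin{lemma}[Common coarsening]\label{lem:meet}
There is $C_\wedge\ge1$ such that $\eta_{\cT\wedge\cT'}\le C_\wedge(\eta_\cT+\eta_{\cT'})$ for all $\cT,\cT'\in\T$.
\end{lemma}

\begin{proof}
Let $v=u_{\cT\wedge\cT'}$, which lies in both $\V_\cT$ and $\V_{\cT'}$. By~\eqref{meet}, each element of $\cT\wedge\cT'$ belongs to $\cT$ or to $\cT'$, so $u_\cT$ or $u_{\cT'}$ is a polynomial on it. Thus~\eqref{cea}, \eqref{veeser} and~\eqref{rel} give
\[
\en{u-v}\lesssim\en{u-u_\cT}+\en{u-u_{\cT'}}\lesssim\eta_\cT+\eta_{\cT'}.
\]
By~\eqref{meet}, the equality in~\eqref{red}, and~\eqref{pert},
\[
\eta_{\cT\wedge\cT'}\le\eta_\cT(v,\cT)+\eta_{\cT'}(v,\cT')
\lesssim\eta_\cT+\eta_{\cT'}+\en{v-u_\cT}+\en{v-u_{\cT'}}\lesssim\eta_\cT+\eta_{\cT'}.\qedhere
\]
\end{proof}

\subsection{Decay of residuals}\label{sec:decay}

We say that $v\in\V_\cT$ has its \emph{sources in} $\cS\subset\cT$ if $a(v,\psi)=0$ for every $\psi\in\V_\cT$ that vanishes on all elements of $\cS$. The next lemma shows that such a function has little residual on elements that are small compared with the sources, or small compared with their distance from the sources.

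\begin{lemma}[Decay]\label{lem:decay}
For each $C_0>0$ there are $C,\delta>0$ with the following property. Let $\cT\in\T$ and $\emptyset\ne\cS\subset\cT$. Let $H\colon\overline\Omega\to(0,\infty)$ be $1$-Lipschitz, with $\min_TH\le C_0h_T$ for all $T\in\cS$. If $v\in\V_\cT$ has its sources in $\cS$, then
\[
\mu_\cT\big(v,\{T\in\cT:\max\nolimits_TH\ge t\,h_T\}\big)\le Ct^{-\delta}\en v\qquad\text{for all }t\ge1 .
\]
\end{lemma}

\begin{proof}
We build meshes that increase to $\cT$ and apply Lemma~\ref{lem:contr} to them. Put $\Gamma(T)=h_T^{-1}\max_TH$. Suppose $T'$ is created by a call of $\REF$, and let $T$ be the marked element given by (R3). Then $h_T\lesssim h_{T'}$ and
\[
\max\nolimits_{T'}H\le\min\nolimits_TH+\diam T+\dist(T,T')+\diam T',
\]
so that
\begin{equation}\label{Gamma}
\Gamma(T')\lesssim1+h_T^{-1}\min\nolimits_TH .
\end{equation}

Let $\cF$ be the set of proper ancestors of the elements of $\cS$, and let $\hT_0=\cT[\cF]$. As $\cF\subset\cB(\cT)$, we have $\hT_0\le\cT$ and $\cS\subset\hT_0$. Since $\cS\ne\emptyset$ and $\Omega$ is bounded, $H\lesssim1$, and so $\Gamma\lesssim1$ on the initial mesh $\cT_0$. Every $T\in\cF$ satisfies $\min_TH\le C_0h_T$, and only such elements are marked in building $\hT_0$. By~\eqref{Gamma}, $\Gamma\lesssim1$ on $\hT_0$.

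Define $\hT_{i+1}=\REF(\hT_i,\hT_i\setminus\cT)$ for $i\ge0$. By (R3), $\hT_i\le\cT$ for all $i$, and hence $\cS\subset\hT_i\cap\cT$. By~\eqref{Gamma} and induction there is a constant $\Lambda>1$ such that
\begin{equation}\label{Gammai}
\Gamma(T)<\Lambda^{i+1}\qquad\text{for all }T\in\hT_i .
\end{equation}

Let $v_i=G_{\hT_i}v$ and $\nu_i=\mu_{\hT_i}(v_i,\hT_i\setminus\cT)$. Given $\psi\in\V_\cT$, let $\phi=\psi-I\psi$, with $I$ from~\eqref{sz} for the pair $\hT_i\le\cT$. Then $\phi\in\V_\cT$ vanishes on the elements of $\hT_i\cap\cT$, so $a(v,\phi)=0$. By~\eqref{ibp} with $f=0$,
\[
a(v-v_i,\psi)=a(v-v_i,\phi)=-a(v_i,\phi)\lesssim\nu_i\en\psi .
\]
Thus $\en{v-v_i}\lesssim\nu_i$ by~\eqref{infsup}. Each element of $\hT_{i+1}\setminus\cT$ is a proper descendant of an element of $\hT_i\setminus\cT$. Therefore~\eqref{pert} and~\eqref{red} give
\[
\nu_{i+1}\le2^{-1/(2d)}\nu_i+C\en{v_{i+1}-v_i}.
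\]
Lemma~\ref{lem:contr} now yields $\nu_i\lesssim\alpha_0^i\nu_0\lesssim\alpha_0^i\en v$ for some $\alpha_0\in(0,1)$. Using~\eqref{pert} and~\eqref{red} again,
\[
\mu_\cT(v,\cT\setminus\hT_i)\le\mu_\cT(v_i,\cT\setminus\hT_i)+C\en{v-v_i}\lesssim\nu_i\lesssim\alpha_0^i\en v .
\]
If $\Lambda^{i+1}\le t<\Lambda^{i+2}$, then by~\eqref{Gammai} the set in the statement lies in $\cT\setminus\hT_i$. This gives the claim with $\Lambda^{-\delta}=\alpha_0$. For $t<\Lambda$ it follows from~\eqref{pert}.
\end{proof}

\subsection{Estimator concentration}\label{sec:conc}

\begin{lemma}[Concentration]\label{lem:conc}
For each $\eps>0$ there is $C_\eps$ such that, for all $\cT\le\cT'$ in $\T$, some $\cN\subset\cT$ satisfies
\[
\#\cN\le C_\eps\,\#(\cT\setminus\cT'),\qquad\eta_\cT(\cT\setminus\cN)\le\eta_{\cT'}+\eps\,\eta_\cT .
\]
\end{lemma}

\begin{proof}
\emph{Splitting by element size.}
Let $\cR=\cT\setminus\cT'$ and $e=u_{\cT'}-u_\cT$. With $I$ from~\eqref{sz}, put $v=Ie$ and $w=e-v$. Then $w$ vanishes on every element outside $\cR$. For $\psi\in\V_\cT$ we have $a(e,\psi)=0$, so the dual form of~\eqref{ibp} gives
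\[
a(v,\psi)=-a^*(\psi,w)=\sum_{T\in\cR}F_T(\psi),\qquad
F_T(\psi)=\langle\cL^*\psi,w\rangle_T-\tfrac12\langle J(\psi),w\rangle_{\partial T}.
\]
The value $F_T(\psi)$ depends only on $\psi|_{\omega_T}$, and $|F_T(\psi)|\lesssim\mu_\cT^*(\psi,T)[w]_T$. For $j\in\mathbb Z$ let
\[
\cG_j=\{T\in\cT:2^{-j-1}<h_T\le2^{-j}\},\qquad\cR_j=\cR\cap\cG_j,\qquad\lambda_j^2=\sum_{T\in\cR_j}[w]_T^2 .
\]
By~\eqref{sz} and~\eqref{rel}, $\sum_j\lambda_j^2\lesssim\en e^2\lesssim\eta_\cT^2$. Define $v_j\in\V_\cT$ by $a(v_j,\psi)=\sum_{T\in\cR_j}F_T(\psi)$ for all $\psi\in\V_\cT$. Then $v=\sum_jv_j$, and
\begin{equation}\label{vj}
|a(v_j,\psi)|\lesssim\lambda_j\,\mu_\cT^*(\psi,\cR_j),\qquad\en{v_j}\lesssim\lambda_j .
\end{equation}
From now on we consider only indices with $\cR_j\ne\emptyset$ and $\cG_i\ne\emptyset$. Distances to $\cR_j$ are distances to the union of its elements.

\emph{Smaller and distant elements.}
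The function $v_j$ has its sources in the set consisting of $\cR_j$ and its face neighbors. By shape regularity, Lemma~\ref{lem:decay} applies with $H=2^{-j}+\dist(\cdot,\cR_j)$ and a fixed $C_0$. On $T\in\cG_i$ we have $H\ge2^{i-j}h_T$. Hence, for $i\ge j$ and any integer $M\ge0$,
\begin{align}
\mu_\cT(v_j,\cG_i)&\lesssim2^{-\delta|i-j|}\lambda_j,\label{levels}\\
\mu_\cT\big(v_j,\{T\in\cT:\dist(T,\cR_j)>2^Mh_T\}\big)&\lesssim2^{-\delta M}\lambda_j.\label{far}
\end{align}
We take $\delta$ small enough to serve for both $a$ and $a^*$.

\emph{Larger elements.}
We show by duality that~\eqref{levels} also holds for $i<j$. Let $\cS$ consist of $\cG_i$ and its face neighbors, and let $U$ be the union of the elements of $\cS$. Define $y\in\V_\cT$ by
\[
a^*(y,\psi)=\int_U\nabla v_j\cdot\nabla\psi+v_j\psi\,dx\qquad\text{for all }\psi\in\V_\cT .
\]
Then $\en y\lesssim\nr{v_j}_{H^1(U)}$, and $y$ has its sources in $\cS$ with respect to $a^*$. Apply Lemma~\ref{lem:decay} to $a^*$ with the constant function $H=2^{-i}$. On $T\in\cR_j$ we have $H\ge2^{j-i}h_T$, so~\eqref{vj} gives
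\[
\nr{v_j}_{H^1(U)}^2=a(v_j,y)\lesssim\lambda_j\,\mu^*_\cT(y,\cR_j)\lesssim\lambda_j\,2^{-\delta(j-i)}\nr{v_j}_{H^1(U)} .
\]
Since $\mu_\cT(v_j,\cG_i)\lesssim\nr{v_j}_{H^1(U)}$ by~\eqref{pert}, this proves~\eqref{levels} for $i<j$.

\emph{The set $\cN$.}
Let
\[
\cN=\bigcup_{i,j:\ |i-j|\le M}\{T\in\cG_i:\dist(T,\cR_j)\le2^Mh_T\}.
\]
An element listed for the index $j$ has volume at least $2^{-d(j+M+1)}$, and it lies in a ball of radius $C2^{2M-j}$ about the barycenter of an element of $\cR_j$. Comparing volumes gives $\#\cN\lesssim2^{3dM}\#\cR$. Using~\eqref{levels} for $|i-j|>M$ and~\eqref{far} for $|i-j|\le M$, we obtain
\[
\mu_\cT(v,\cG_i\setminus\cN)\lesssim\sum_j2^{-\delta\max\{|i-j|,M\}}\lambda_j .
\]
By Young's inequality for convolutions,
\begin{equation}\label{young}
\mu_\cT(v,\cT\setminus\cN)\lesssim(M+1)2^{-\delta M}\Big(\sum_j\lambda_j^2\Big)^{1/2}\lesssim(M+1)2^{-\delta M}\eta_\cT .
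\end{equation}
If $M$ exceeds a constant fixed by shape regularity, then $\cN$ contains $\cR$ and all its face neighbors. For $T\notin\cN$ the patch $\omega_T$ is then unrefined, and $u_{\cT'}=u_\cT+v$ on it. By~\eqref{pert},
\[
\eta_\cT(\cT\setminus\cN)\le\eta_\cT(u_\cT+v,\cT\setminus\cN)+\mu_\cT(v,\cT\setminus\cN)\le\eta_{\cT'}+\mu_\cT(v,\cT\setminus\cN).
\]
It remains to take $M$ large in~\eqref{young}.
\end{proof}

Put $\kappa=\frac12(1-\bar\theta^2)^{1/2}$ and apply the lemma with $\eps=\kappa$. If $\eta_{\cT'}\le\kappa\eta_\cT$, then $\eta_\cT^2(\cT\setminus\cN)\le(1-\bar\theta^2)\eta_\cT^2$, that is, $\eta_\cT(\cN)\ge\bar\theta\eta_\cT$. Therefore
\begin{equation}\label{compare}
\cT\le\cT'\ \text{ and }\ \eta_{\cT'}\le\kappa\eta_\cT\qquad\Longrightarrow\qquad m_\cT^\rp\lesssim\#(\cT\setminus\cT').
\end{equation}

\subsection{Counting the marked elements}\label{sec:count}

\begin{lemma}[Total number of marks]\label{lem:count}
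There is $C_*\ge1$ with the following property. Let $\cT_0\le\dots\le\cT_k$ be any nested meshes in $\T$, and let $\cT_*\in\T$ satisfy $\eta_k>C_*\eta_{\cT_*}$. Then
\[
m_k^\rp+\sum_{\substack{j<k\\ j\text{ a primal step}}}m_j^\rp\ \lesssim\ \#\cT_*-\#\cT_0 .
\]
\end{lemma}

\begin{proof}
Put $\kappa'=\kappa/(2C_\wedge)$ and $C_*=\Cmon^2/\kappa'$. Fix an integer $L\ge1$ with $\Clin\alpha^L\le\kappa'$. Let $k_1<\dots<k_{r-1}$ be the primal steps before $k$, and let $k_r=k$. By~\eqref{rel},
\[
\eta_{\cT_{k_i}\vee\cT_*}\le\Cmon\eta_{\cT_*}\le\Cmon C_*^{-1}\eta_k\le\kappa'\eta_{k_i}\qquad\text{for }i\le r.
\]
By Theorem~\ref{thm:lin}, $\eta_{k_{i+L}}\le\kappa'\eta_{k_i}$ if $i+L\le r$. Define
\[
\cT_i'=\begin{cases}(\cT_{k_i}\vee\cT_*)\wedge\cT_{k_{i+L}}&\text{if }i+L\le r,\\ \cT_{k_i}\vee\cT_*&\text{if }i+L>r,\end{cases}
\qquad\cR_i=\cT_{k_i}\setminus\cT_i'.
\]
In both cases $\cT_i'\ge\cT_{k_i}$ and $\eta_{\cT_i'}\le\kappa\eta_{k_i}$; in the first case this uses Lemma~\ref{lem:meet}. By~\eqref{compare},
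\[
m_{k_i}^\rp\lesssim\#\cR_i .
\]

An element $T\in\cR_i$ lies in $\cB(\cT_i')$ but not in $\cB(\cT_{k_i})$, so $T\in\cB(\cT_*)$. If $i+L\le r$, then also $T\in\cB(\cT_{k_{i+L}})$ by~\eqref{meet}. In that case $T$ is not an element of $\cT_{k_{i'}}$ for any $i'\ge i+L$, and so $T\notin\cR_{i'}$. Each member of $\cB(\cT_*)$ therefore belongs to at most $L$ of the sets $\cR_i$, and
\[
\sum_{i=1}^rm_{k_i}^\rp\lesssim\sum_{i=1}^r\#\cR_i\le L\,\#\cB(\cT_*)=L(\#\cT_*-\#\cT_0).\qedhere
\]
\end{proof}

We take $C_*$ large enough to serve for the dual problem as well.

\subsection{Instance optimality of GOAFEM}

\begin{theorem}[Instance optimality]\label{thm:main}
Let Assumptions~\ref{as:data} and~\ref{as:mesh} hold, and let $0<\theta\le\bar\theta<1$ and $\Cmark\ge1$ be arbitrary. There is $C\ge1$, independent of $f$ and $g$, such that the following hold for all $k\ge0$, with $N_k=\#\cT_k-\#\cT_0$.
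\begin{enumerate}
\item[1)] GOAFEM with the balanced marking \textup{(B)} satisfies both
\begin{align}
\eta_k&\le C\sigma_{N_k/C}(u),\label{optp}\\
\zeta_k&\le C\sigma_{N_k/C}(z),\label{optd}
\end{align}
and its goal error satisfies
\begin{equation}\label{optg}
|g(u)-g(u_k)|\le C\sigma_{N_k/C}(u)\,\sigma_{N_k/C}(z).
\end{equation}
\item[2)] The standard AFEM \textup{(S)} satisfies~\eqref{optp}.
\item[3)] For each $k$, the union marking \textup{(U)} satisfies at least one of~\eqref{optp} and~\eqref{optd}.
\end{enumerate}
\end{theorem}

\begin{proof}
If $N_k=0$, then~\eqref{optp} and~\eqref{optd} are trivial. Let $N_k>0$, let $C\ge\Cmon C_*$, and put $N=N_k/C$. The implied constants in this proof do not depend on $C$.

Suppose that~\eqref{optp} fails. Then some $\cT_*\in\T_N$ satisfies $\eta_k>\Cmon C_*\eta_{\cT_*}$. By~\eqref{rel}, $\eta_j>C_*\eta_{\cT_*}$ for all $j\le k$. Lemma~\ref{lem:count} and~\eqref{dorfler} give
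\begin{equation}\label{budget}
\#\cM_j^\rp+\sum_{\substack{i<j\\ i\text{ a primal step}}}\#\cM_i^\rp\lesssim N\qquad\text{for all }j\le k .
\end{equation}

1) Every step at which $\cM_i^\rp$ is selected is a primal step. Thus $W_j^\rp+\#\cM_j^\rp\lesssim N$ for all $j\le k$, and in particular $W_k^\rp\lesssim N$. If the dual set is never selected before step $k$, then $W_k^\rd=0$. Otherwise let $j<k$ be the last step at which it is selected. The selection rule gives
\[
W_k^\rd=W_j^\rd+\#\cM_j^\rd\le W_j^\rp+\#\cM_j^\rp\lesssim N .
\]
By (R4),
\[
N_k\lesssim\sum_{j<k}\#\cM_j\le\Cmark(W_k^\rp+W_k^\rd)\lesssim N=N_k/C .
\]
This is impossible when $C$ is large, which proves~\eqref{optp}. Exchanging the two problems proves~\eqref{optd}. Since $\sigma_N$ is nonincreasing in $N$, \eqref{optg} follows from~\eqref{goal} after enlarging $C$.

2) Every step is primal, so~\eqref{budget} and (R4) give the same contradiction $N_k\lesssim N_k/C$.

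3) Every step is both primal and dual. If~\eqref{optp} and~\eqref{optd} both fail, then~\eqref{budget} and its dual version give $N_k\lesssim\sum_{j<k}(\#\cM_j^\rp+\#\cM_j^\rd)\lesssim N_k/C$, again a contradiction.
\end{proof}

The constant in front of the estimators can be moved entirely into the element count.

\begin{corollary}[Comparison with smaller meshes]\label{cor:one}
There is $\gamma>0$, independent of $f$ and $g$, such that under \textup{(B)}
\[
\eta_k\le\eta_\cT\quad\text{and}\quad\zeta_k\le\zeta_\cT\qquad\text{for all }\cT\in\T\text{ with }\#\cT\le\gamma\,\#\cT_k .
\]
The first inequality also holds under \textup{(S)}.
\end{corollary}

\begin{proof}
We have $\REF(\cT,\cT)=\cT[\cB(\cT)\cup\cT]$, so $\#\REF(\cT,\cT)\lesssim\#\cT$ by~\eqref{closure}. Refining all elements is both a primal and a dual step. Let $C$ be the constant of Theorem~\ref{thm:main}. By Theorem~\ref{thm:lin}, a fixed number of such steps turns $\cT$ into a mesh $\cT_*$ with $C\eta_{\cT_*}\le\eta_\cT$, $C\zeta_{\cT_*}\le\zeta_\cT$ and $\#\cT_*\le C_1\#\cT$. Take $\gamma=1/(CC_1)$. Then $\#\cT\le\gamma\,\#\cT_k$ implies $\cT_*\in\T_{N_k/C}$, and Theorem~\ref{thm:main} applies.
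\end{proof}

\subsection{Rates and inexact solves}

For $s>0$ let $|u|_s=\sup_{N\ge0}(N+1)^s\sigma_N(u)$, and write $u\in\cA_s$ if this is finite; similarly for $z$. The second case below removes the smallness condition on $\theta$ for the markings of~\cite{MS,FPZ} that are based on the smaller D\"orfler set.

\begin{corollary}[Optimal rates]\label{cor:rates}
Let $u\in\cA_s$ and $z\in\cA_t$. Suppose that either \textup{(B)} is used, or every step is primal or dual and $\#\cM_k\le\Cmark\min\{m_k^\rp,m_k^\rd\}$. Then
\[
|g(u)-g(u_k)|\lesssim\eta_k\zeta_k\lesssim|u|_s\,|z|_t\Big(\sum_{j\le k}\#\cT_j\Big)^{-(s+t)} .
\]
\end{corollary}

\begin{proof}
We may assume $\eta_k\zeta_k>0$. For $j\le k$ put $Z_j=(|u|_s|z|_t/(\eta_j\zeta_j))^{1/(s+t)}$. By~\eqref{linprod}, $1\le Z_0\le\sum_{i\le j}Z_i\lesssim Z_j$. It therefore suffices to show $\#\cT_j\lesssim Z_j$. Under (B) this follows from~\eqref{optp} and~\eqref{optd}.

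In the second case, let $N\ge0$ be the least integer with $C_*\sigma_N(u)<\eta_j$. Then $N\lesssim(|u|_s/\eta_j)^{1/s}$ by minimality, and $m_j^\rp\lesssim N$ by Lemma~\ref{lem:count}. Similarly $m_j^\rd\lesssim(|z|_t/\zeta_j)^{1/t}$. Hence
\[
\#\cM_j\lesssim(m_j^\rp)^{s/(s+t)}(m_j^\rd)^{t/(s+t)}\lesssim Z_j,
\]
and (R4) gives $\#\cT_j\lesssim Z_j$.
\end{proof}

\begin{remark}[Inexact solves]\label{rem:inexact}
Suppose that nearly minimal D\"orfler sets with parameter $\vartheta\in(0,1)$ are computed from approximations $\tilde u_k,\tilde z_k\in\V_k$ with
\[
\en{u_k-\tilde u_k}\le\lambda\,\eta_k(\tilde u_k,\cT_k),\qquad\en{z_k-\tilde z_k}\le\lambda\,\zeta_k(\tilde z_k,\cT_k).
\]
By~\eqref{pert}, $|\eta_k(\tilde u_k,\cS)-\eta_k(\cS)|\le\tau\eta_k(\tilde u_k,\cT_k)$ for all $\cS\subset\cT_k$, with $\tau\lesssim\lambda$, and likewise for $\zeta$. If $\tau<\min\{\vartheta,(1-\vartheta)/2\}$, the computed sets satisfy~\eqref{dorfler} with
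\[
\theta=\frac{\vartheta-\tau}{1+\tau},\qquad\bar\theta=\frac{\vartheta+\tau}{1-\tau}<1 .
\]
The results of this section then apply. The computable value $g(\tilde u_k)+f(\tilde z_k)-a(\tilde u_k,\tilde z_k)$ differs from $g(u)$ by $|a(u-\tilde u_k,z-\tilde z_k)|\lesssim\eta_k\zeta_k$.
\end{remark}

\section{Comparison with the union marking}\label{sec:example}

We now show that~\eqref{optg}, and even the rate $s+t$, can fail under (U). The reason is that a dual D\"orfler step at every iteration can force $\#\cT_k$ to grow exponentially in $k$, while the mesh gains at most one generation per step. A primal singularity that needs many generations but few elements is then resolved too late.

Let $\Omega=(0,1)^2$, $A=\mathrm{Id}$, $b=0$ and $c=0$. Let $\cT_0$ consist of the four triangles cut out by the diagonals, with the center as newest vertex. The triangles of generation $2j$ form the mesh $\cU_j$ of squares of side $2^{-j}$, each cut by both diagonals. Let $K_0$ be the triangle with vertices $(0,0)$, $(1,0)$, $(\frac12,\frac12)$, and let $K_j=2^{-j}K_0\in\cU_j$.

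\begin{theorem}[Suboptimality of the union marking]\label{thm:counter}
In this setting let $n\ge2$. There are $f,g\in L_\infty(\Omega)$ with the following properties.
\begin{enumerate}
\item[1)] $\sigma_N(u)$ decays exponentially in $N$. In particular $u\in\cA_s$ for all $s$, and under \textup{(B)} there are $C,\gamma>0$ with $|g(u)-g(u_k)|\le C\exp(-\gamma\,\#\cT_k)$ for all $k$.
\item[2)] Let $\theta\in(0,1)$, and use \textup{(U)} or any other marking for which every step is both primal and dual. Then there are $\gamma>0$ and $r<\infty$ such that
\[
|g(u)-g(u_k)|\ge\gamma\,(\#\cT_k)^{-r}\qquad\text{for infinitely many }k .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The data.}
Let $D=K_1+(\frac12,0)$. This triangle belongs to $\cU_1$ and lies in $K_0$, and the sets $2^{-j}D\subset K_j$ have disjoint interiors. The Zwart--Powell element~\cite{Zw} is a nonzero, compactly supported $C^1$ function that is piecewise quadratic on the integer grid with both diagonals. Take its $n$-fold difference in $x_1$ with unit step, and then scale and translate it. For some $q$ we obtain a function $\psi\ne0$ of class $C^1$, piecewise quadratic on $\cU_q$ and supported in the interior of $D$, with
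\begin{equation}\label{moments}
\int\psi\,p\,dx=0\qquad\text{for all }p\in\PP_{n-1}.
\end{equation}
The function $\psi_j(x)=4^{-j}\psi(2^jx)$ is supported in $2^{-j}D$, is piecewise quadratic on $\cU_{q+j}$, and also satisfies~\eqref{moments}. With $\Sigma=\{l!:l\ge1\}$, set
\[
u=\sum_{j\in\Sigma}\psi_j,\qquad f=-\Delta u,\qquad g=u+x_1^{n-1}.
\]
Since $\nr{\psi_j}_{H^2}\lesssim2^{-j}$ and $\nr{\Delta\psi_j}_{L_\infty}$ is independent of $j$, we have $u\in H^2_0(\Omega)$ and $f,g\in L_\infty(\Omega)$. Constants in this proof may depend on $\psi$.

\emph{Proof of 1).}
Given $M\ge1$, let $\cF$ be the set of proper ancestors of the triangles of $\cU_{q+j}$ inside $K_j$, for $0\le j<M$. Then $\#\cF\le(4^q+2)M$, so $\cT=\cT[\cF]$ has $O(M)$ elements by~\eqref{closure}. The partial sum $v=\sum_{j\in\Sigma,\,j<M}\psi_j$ lies in $\V_\cT$ and has no jumps. By~\eqref{pert} and~\eqref{cea},
\[
\eta_\cT\lesssim\eta_\cT(v,\cT)+\en{u-v}\lesssim\nr{u-v}_{H^2}\lesssim2^{-M}.
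\]
Thus $\sigma_N(u)$ decays exponentially. The bound for (B) follows from~\eqref{optg} and $\sigma_N(z)\le\zeta_0$.

\emph{Proof of 2).}
By Theorem~\ref{thm:lin}, $\eta_k+\zeta_k\lesssim\alpha^k$. On an element $T$ outside $K_0$ we have $g=x_1^{n-1}$ and $\Delta z_k\in\PP_{n-2}$. The triangles fall into finitely many classes under translation and dilation, so $\zeta_k^2(z_k,T)\gtrsim|T|^{n+1}$ by scaling. These elements have total area $3/4$, and H\"older's inequality gives $\zeta_k^2\gtrsim(\#\cT_k)^{-n}$. Hence
\begin{equation}\label{growth}
\#\cT_k\gtrsim\alpha^{-2k/n}.
\end{equation}

Next we claim that
\begin{equation}\label{gap}
j\in\Sigma\ \text{ and }\ \psi_j\notin\V_k\qquad\Longrightarrow\qquad\en{u-u_k}\gtrsim4^{-j}.
\end{equation}
Indeed, some element of $\cT_k$ then contains two triangles of $\cU_{q+j}$ with a common edge on which $\psi_j$ is given by different quadratics. Both triangles lie in $2^{-j}D$. On their union $u=\psi_j$, whereas $u_k$ is a single polynomial. After rescaling there are only finitely many such pairs, and on each of them $\psi$ has positive distance from $\PP_n$ in the $H^1$ seminorm. This seminorm is invariant under dilation in two dimensions, so~\eqref{gap} follows.

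Now let $k=l!$ with $l$ large. Every $j\in\Sigma$ with $j<k$ satisfies $j\le k/l$. Since $\en{u-u_k}\lesssim\alpha^k=o(4^{-k/l})$, \eqref{gap} shows that $\psi_j\in\V_k$ for all these $j$. The remainder $w=\sum_{j\in\Sigma,\,j\ge k}\psi_j$ is supported in $K_k$. By (R3) all elements of $\cT_k$ have generation at most $k$, so $K_k$ lies in a single element. For $v\in\V_k$ we therefore have $a(w,v)=-\langle w,\Delta v\rangle_{K_k}=0$ by~\eqref{moments}. It follows that $u_k=u-w$. By~\eqref{moments} and the disjointness of the supports,
\[
g(u)-g(u_k)=\int_\Omega(u+x_1^{n-1})\,w\,dx=\nr w_{L_2}^2\ge\nr{\psi_k}_{L_2}^2=64^{-k}\nr\psi_{L_2}^2 .
\]
Together with~\eqref{growth} this proves 2), with $r=3n\log2/\log(1/\alpha)$.
\end{proof}

\begin{remark}[Linear elements]
For $n=1$ the union marking is not instance optimal for the product $\eta_k\zeta_k$, whatever $\theta$ is. In the same setting take $g=1$ and $f=|K_j|^{-1/2}\chi_{K_j}$, and consider step $k=j$. The element containing $K_j$ has generation at most $j$, so $\eta_j\gtrsim2^{-j/2}$. As in~\eqref{growth}, $\zeta_j\gtrsim(\#\cT_j)^{-1/2}$ and $\#\cT_j\gtrsim\alpha^{-2j}$.

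On the other hand, $K_j$ has an edge on $\partial\Omega$, so $\en u\lesssim2^{-j}$ by Friedrichs' inequality. There is a mesh $\cT$ with $O(j)$ elements in which all proper ancestors of $K_j$ are bisected, and on it $\eta_\cT\lesssim\eta_\cT(0,\cT)+\en u\lesssim2^{-j}$. Also $\sigma_N(z)\lesssim N^{-1/2}$, by uniform refinement and $z\in H^2(\Omega)$. For every fixed $C$ it follows that
\[
\frac{\eta_j\,\zeta_j}{\sigma_{N_j/C}(u)\,\sigma_{N_j/C}(z)}\to\infty\qquad\text{as }j\to\infty .
\]
\end{remark}

\begin{remark}[Weighted marking]
The weighted marking of~\cite{BET}, in the form studied in~\cite{FPZ}, takes a nearly minimal set $\cM_k$ with
\[
\eta_k^2(\cM_k)/\eta_k^2+\zeta_k^2(\cM_k)/\zeta_k^2\ge2\vartheta^2 .
\]
If $\vartheta^2<1/2$, Corollary~\ref{cor:rates} applies with $\theta=\vartheta$ and $\bar\theta=\sqrt2\,\vartheta$. If $1/2<\vartheta^2<1$, every step is both primal and dual with $\theta^2=2\vartheta^2-1$, and Theorem~\ref{thm:counter} applies. The threshold for rate optimality of this marking is therefore $\vartheta^2=1/2$.
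\end{remark}

\section{Conclusion}\label{sec:end}

We proved that D\"orfler marking, with any parameter below one, yields instance optimal meshes for second order nonsymmetric elliptic problems in any dimension $d\ge2$. This holds for the standard AFEM, and it holds for the primal and dual problems at once when the accumulated numbers of marks are balanced. Marking both D\"orfler sets at every step keeps linear convergence but can lose the optimal rate in the goal functional.

Some limits of these results should be noted. As in~\cite{MS,FPZ,IP}, the benchmark for the goal error is the product of the best primal and dual total errors. The goal error on a particular mesh can be smaller than this product, for instance by cancellation. Our constants depend on the coefficients and on $n$, and we do not claim robustness under dominant convection. Theorem~\ref{thm:counter} requires $n\ge2$, so we have not decided whether the union marking attains the rate $s+t$ for linear elements. Finally, for the markings of~\cite{MS,FPZ}, which keep no counters, we have proved optimal rates for all $\theta<1$ but not instance optimality.

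\end{document}
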